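\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs,enumerate,hyperref}

\newtheorem*{thmM}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sys}{Sys}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\pr}{pr}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\GL}{\mathrm{GL}}
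\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bb}{{\bar\beta}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}

\title{Reduction to depth zero for local theta correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 11F27}
\keywords{local theta correspondence, moment maps, coefficient systems}

\begin{document}

\begin{abstract}
By the work of Loke and Ma, theta lifts between complex supercuspidal representations are governed by moment maps and by theta correspondences over finite fields, when $p$ is large. In this paper, we show that the same two ingredients govern the whole Weil representation. We treat every type~I dual pair in odd residue characteristic $p$, with coefficients in any $\overline{\bZ}[1/p]$-algebra. We construct equivalences of categories under which each component of the Weil representation becomes a depth zero Weil representation tensored with an invertible bimodule. Then we resolve the depth zero Weil representation by Weil representations over the residue field. It follows that big, higher and modular theta lifts of all irreducible representations reduce to depth zero, and that the Weil representation is compatible with close local fields.
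\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to reduce the local theta correspondence, on the category of all smooth representations, to depth zero and from there to the residue field. The model for such a reduction is the theorem of Loke and Ma \cite{LM} on supercuspidal representations.

\subsection{Notation}
Let $F$ be a non-Archimedean local field, of any characteristic, whose residue field $\ff$ has odd characteristic $p$. Let $\varpi$ be a uniformizer, let $\fp$ be the maximal ideal, and normalize the valuation by $\val(\varpi)=1$. We fix an additive character $\psi$ of conductor $\fp$. Let $R$ be a commutative algebra over $\overline{\bZ}[1/p]$, where $\overline\bZ$ is the ring of algebraic integers. Examples are $\mathbb C$, and $\overline\bZ_\ell$ and $\overline{\mathbb F}_\ell$ for any $\ell\ne p$. All representations are smooth representations on $R$-modules.

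Let $D$ be $F$, a quadratic field extension of $F$, or the quaternion division algebra over $F$, with its standard involution. Let $V$ be a non-degenerate $\epsilon$-Hermitian right $D$-space. By a \emph{classical group} $G$ we mean the isometry group $\rU(V)$ or, if $V$ is symplectic, possibly its metaplectic double cover $\Mp(V)$. The category $\Rep(G)$ consists of all representations in the first case and of the genuine ones in the second. For a non-degenerate subspace $V_0$, we let $G(V_0)$ be $\rU(V_0)$ or $\Mp(V_0)$ accordingly.

\subsection{Slopes}
A point $x$ of the building $\cB(G)$ is a self-dual lattice function $t\mapsto\Lambda_{x,t}$ in $V$. It defines Moy--Prasad filtrations $G_{x,t}$ and $\fg_{x,t}$. For $r>0$, an element $\beta\in\fg_{x,-r}$ defines a character $\psi_\beta$ of $G_{x,r}$. We call $\beta$ \emph{pure} if $\beta\Lambda_{x,t}=\Lambda_{x,t-r}$ for all $t$. Let $\Rep^r(G)$ be the category of representations generated by vectors on which some $G_{x,r}$ acts by $\psi_\beta$ with $\beta$ pure. Let $\Rep^0(G)$ be the category of depth zero representations. Each of these is a direct factor of $\Rep(G)$ (cf. Section~\ref{sec:slope}).

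A \emph{slope decomposition} $V_\bullet$ is an orthogonal decomposition $V=\bigoplus_{r\ge0}V_r$, taken up to $\rU(V)$-conjugacy. We set
\[
G(V_\bullet):=G(V_0)\times\prod_{r>0}\rU(V_r).
\]
Let $\Rep^\bullet(G(V_\bullet))$ be the category of representations whose restriction to the $r$-th factor lies in $\Rep^r$ for every $r$.

\subsection{Statement of the main theorem}
Let $V'$ be a $(-\epsilon)$-Hermitian space and let $(G,G')$ be the corresponding type~I dual pair. Both members are isometry groups, except that the partner of an odd orthogonal group is metaplectic. We call this exception the \emph{metaplectic case}. The group $G\times G'$ has a Weil representation $\omega=\omega_{V,V'}$, which is defined up to twisting by a character (cf. Section~\ref{sec:model}). Let $\omega^r$ be its largest summand which lies in $\Rep^r$ for both groups.

A point $z$ of $\cB(G)\times\cB(G')$ defines a symplectic space over $\ff$, in which the reductive quotients of the two stabilizers form a dual pair. Let $\overline\omega_z\subseteq\omega$ be the Weil representation of this finite dual pair, as it appears in the generalized lattice model.

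\begin{thmM}
\begin{enumerate}[(i)]
\item For every classical group $G$, there is an equivalence of categories
\[
\Phi_G\colon\Rep(G)\xrightarrow{\ \sim\ }\prod_{V_\bullet}\Rep^\bullet(G(V_\bullet)).
\]
\item The component of $(\Phi_G\boxtimes\Phi_{G'})(\omega_{V,V'})$ at $(V_\bullet,V'_\bullet)$ is zero unless $\dim V_r=\dim V'_r$ for all $r>0$. In that case it is isomorphic to
\[
\omega^0_{V_0,V'_0}\boxtimes\Big(\mathop{\boxtimes}_{r>0}\omega^r_{V_r,V'_r}\Big),
\]
where the twists of the factors are determined by \eqref{eq:four}.
\item For $r>0$ and $n\ge1$, the functors $\pi\mapsto(\omega^r_{V,V'}\otimes\pi)_{\rU(V)}$ define an equivalence
\[
\prod_{\dim V=n}\Rep^r(\rU(V))\xrightarrow{\ \sim\ }\prod_{\dim V'=n}\Rep^r(\rU(V')).
\]
Here $V$ and $V'$ run over the isometry classes of $\epsilon$-Hermitian and $(-\epsilon)$-Hermitian spaces.
\item Let $\Gamma=G\times G'$ and let $d$ be the sum of the Witt indices of $V$ and $V'$. There is an exact sequence
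\[
0\to\bigoplus_{\dim\sigma=d}\cInd_{\Gamma_\sigma}^{\Gamma}\overline\omega_\sigma\to\cdots\to
\bigoplus_{\dim\sigma=0}\cInd_{\Gamma_\sigma}^{\Gamma}\overline\omega_\sigma\to\omega^0_{V,V'}\to0,
\]
where $\sigma$ runs over the finitely many orbits of cells in a subdivision of $\cB(G)\times\cB(G')$.
\end{enumerate}
\end{thmM}

\begin{remarks}
1. Suppose $R$ is an algebraically closed field and $\pi$ is irreducible. Write $\Phi_G(\pi)=\pi_0\boxtimes\pi_+$, where $\pi_0$ is the depth zero factor. Then the big theta lift of $\pi$ is $\Theta(\pi_0)\boxtimes\theta(\pi_+)$ with $\theta(\pi_+)$ irreducible, and the same formula holds for the higher lifts (Corollary~\ref{cor:irr}). The second factor is computed on types by moment maps (Corollary~\ref{cor:types}), and the first by finite field lifts (Corollary~\ref{cor:zero}).

2. Loke and Ma \cite{LM} split a supercuspidal datum into blocks, lift the blocks of positive depth by moment maps, and lift the depth zero block following Pan \cite{Pan0}. They work over $\mathbb C$, with $F$ of characteristic zero and $p$ large. Our computations at a single point of the building are modelled on theirs. Depth preservation is due to Aubert and Pan \cite{Au,PanD}.

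3. For irreducible complex representations, the small theta lift is known in terms of Langlands parameters for symplectic-orthogonal and unitary pairs \cite{AG,BHa}. The Main Theorem concerns the bimodule $\omega$ itself, and it does not use the Langlands correspondence. The closest relatives of (iii) are the generic irreducibility of big theta lifts \cite{CZ} and the $C^*$-algebraic Morita equivalence of \cite{MeS}, both over $\mathbb C$.

4. In characteristic $\ell$, Howe duality for type~I pairs is proved in \cite{Tr,Dr} for $\ell$ large or strongly banal. Theta correspondences in families are studied in \cite{MT} for type~II pairs. Here $\ell\neq p$ is arbitrary.

5. For a single tame group, reduction to depth zero is established in \cite{AFMO,DF}, following ideas that go back to \cite{HM}. The strategy for (i), namely to compare coefficient systems through a coherent family of Heisenberg representations, is that of Dat and Fintzen \cite{DF}; see also \cite{Dat}. Our decomposition is coarser than theirs, but it needs no tameness. We build the family from the Weil representation of another dual pair, and this makes (ii) accessible.

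6. We do not treat $p=2$.
\end{remarks}

\subsection{Organization of the paper}
Sections~\ref{sec:prelim} and~\ref{sec:coef} contain preliminaries on lattice models and coefficient systems. In Section~\ref{sec:res} we resolve the part of $\omega$ of depth at most $r$, which proves (iv). In Section~\ref{sec:slope} we separate the largest slope from the others. The case of one positive slope, which is (iii), occupies Section~\ref{sec:pure}. Parts (i) and (ii) are proved in Sections~\ref{sec:I} and~\ref{sec:II}, and the corollaries in Section~\ref{sec:app}. Appendix~\ref{sec:cover} supplies a sign needed in the metaplectic case.

\section{Preliminary: Lattice models}\label{sec:prelim}

\subsection{Dual pairs and moment maps}
Let $\fa=\End_D(V)$, with adjoint involution $*$ and reduced trace $\tr\colon\fa\to F$. Let $\fg$ be the space of skew elements. For $\beta,X,Y\in\fg$ we put
\[
\inn XY_\beta:=\tfrac12\tr(\beta[X,Y])=\tr(\beta XY).
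\]
Primes denote the corresponding objects for $V'$.

Let $W=\Hom_D(V,V')$. The adjoint $w^\star$ of $w\in W$ is defined by $\inn{wv}{v'}=\inn v{w^\star v'}$, and the symplectic form on $W$ is $\inn{w_1}{w_2}=\tr(w_1^\star w_2)$. The groups and their Lie algebras act by $(g,g')\cdot w=g'wg^{-1}$ and $(X,X')\cdot w=X'w-wX$. The moment maps are
\[
M(w)=w^\star w\in\fg,\qquad M'(w)=-ww^\star\in\fg'.
\]
With this sign, the isometry $w\mapsto w^\star$ exchanges the roles of $V$ and $V'$ in everything below. A direct computation (cf. \cite[Lemmas~2.2 and~6.3]{LM}) gives $\inn{X\cdot w}w=\tr(M(w)X)$, and shows that
\begin{equation}\label{eq:iota}
\iota_w\colon\fg\oplus\fg'\to W,\qquad (X,X')\mapsto(X,X')\cdot w
\end{equation}
pulls the symplectic form back to $\inn{\ }{\ }_{M(w)}\oplus\inn{\ }{\ }_{M'(w)}$.

Since $p$ is odd, the binomial series defines $(1+Y)^{\pm1/2}$ for every topologically nilpotent operator $Y$. All square roots below have this meaning.

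\subsection{Lattice functions and buildings}\label{sec:lattice}
We refer to \cite{BT,BS} for the following facts. Put $D_t=\{a\in D\mid\val(a)\ge t\}$. A lattice function in $V$ has the form $\Lambda_t=\bigoplus v_iD_{t-a_i}$ for some basis $(v_i)$ and real numbers $a_i$. We write $\Lambda_{t^+}=\bigcup_{u>t}\Lambda_u$ and $\Lambda_{t:u}=\Lambda_t/\Lambda_u$, and $-t^+$ means $(-t)^+$. Any two lattice functions are split by a common basis. They form a CAT(0) space in which geodesics are obtained by interpolating the $a_i$ linearly. The duality
\[
\Lambda^\sharp_t=\{v\mid\inn v{\Lambda_u}\subseteq D_{t+u}\text{ for all }u\}
\]
is an isometric involution, and $\cB(G)$ is its fixed set. In particular, \emph{the midpoint of $\Lambda$ and $\Lambda^\sharp$ is self-dual.} The apartment of a Witt basis contains a closed simplex $\Delta$ which meets each $\rU(V)$-orbit in $\cB(G)$ exactly once.

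For $x\in\cB(G)$ and $y\in\cB(G')$ we set
\begin{align*}
\fa_{x,t}&=\{X\in\fa\mid X\Lambda_{x,u}\subseteq\Lambda_{x,u+t}\text{ for all }u\},\\
\sB_{x,y,t}&=\{w\in W\mid w\Lambda_{x,u}\subseteq\Lambda'_{y,u+t}\text{ for all }u\}.
\end{align*}
Subspaces of $\fa$ and $W$ carry the induced filtrations. With respect to $\psi$, the duals of $\fa_{x,t}$ and $\sB_{x,y,t}$ are $\fa_{x,-t^+}$ and $\sB_{x,y,-t^+}$. Let $G_x$ be the stabilizer of $x$. For $t>0$ or $t=0^+$ put $G_{x,t}=\rU(V)\cap(1+\fa_{x,t})$. A pro-$p$ group lifts uniquely to a double cover, so $G_{x,t}$ is a subgroup of $G$ in all cases.

The Cayley transform $c(X)=(1+X/2)(1-X/2)^{-1}$ maps $\fg_{x,t}$ bijectively onto $G_{x,t}$. We put $\psi_\beta(c(X))=\psi(\frac12\tr(\beta X))$. Throughout the paper $s:=r/2$. For $r>0$ and $X,Y\in\fg_{x,s}$ we have
\begin{equation}\label{eq:cayley}
c(X)c(Y)\equiv c(X+Y+\tfrac12[X,Y])\pmod{G_{x,r^+}}.
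\end{equation}
Hence $G_{x,s^+}/G_{x,r^+}$ is abelian, and its characters are the $\psi_\beta$ with $\beta\in\fg_{x,-r:-s}$. The characters of $G_{x,r}/G_{x,r^+}$ are the $\psi_\beta$ with $\beta\in\fg_{x,-r:-r^+}$.

\subsection{Generalized lattice model}\label{sec:model}
Let $S$ be the Schr\"odinger model attached to $W$ and $\psi$. It carries operators $\rho(w)$ with
\begin{equation}\label{eq:heis}
\rho(w_1)\rho(w_2)=\psi(\tfrac12\inn{w_1}{w_2})\rho(w_1+w_2),
\end{equation}
and an action of $\Mp(W)$ with $g\rho(w)g^{-1}=\rho(gw)$. The usual formulas make sense for functions with values in $\overline\bZ[1/p]$, and we extend scalars to $R$. We use the following standard facts (cf. \cite[Chapters~2 and~3]{MVW}, \cite{Ku} and \cite[\S2.3]{LM}). Let $A\subseteq W$ be a lattice contained in its dual $A^\perp$.
\begin{enumerate}[(W1)]
\item The module $S^A$ is finite free, and $\End_R(S^A)$ is the twisted group algebra of $A^\perp/A$ defined by \eqref{eq:heis}. We call it the \emph{Heisenberg module} of $A^\perp/A$.
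\item Suppose $\fp A^\perp\subseteq A$. If a pro-$p$ subgroup of $\Sp(W)$ preserves $A$ and acts trivially on $A^\perp/A$, then its lift to $\Mp(W)$ acts trivially on $S^A$.
\item There is an action $\omega$ of $G\times G'$ on $S$, genuine on a metaplectic factor, in which each element acts by a root of unity times an element of $\Mp(W)$ above it.
\end{enumerate}
After twisting by a character, the roots of unity in (W3) have $2$-power order. Then pro-$p$ subgroups act through their lifts to $\Mp(W)$. Any action as in (W3) with this last property is called a \emph{Weil representation}.

Fix $(x,y)$ and write $\sB=\sB_{x,y}$. The module $\overline\omega_{(x,y)}$ of the introduction is $S^{\sB_{0^+}}$. Put $S_w=\rho(w)S^{\sB_{0^+}}$. These are the eigenspaces of $\sB_{0^+}$, so
\begin{equation}\label{eq:support}
S^{\sB_{t^+}}=\bigoplus_{w\in\sB_{-t:0}}S_w\qquad(t\ge0).
\end{equation}

\begin{lemma}[cf. {\cite[Lemma~2.4]{LM}}]\label{lem:action}
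Let $t>0$, $w\in\sB_{-t}$, $X\in\fg_{x,t}$ and $v\in S^{\sB_{0^+}}$. Then
\[
\omega(c(X))\rho(w)v=\psi_{M(w)}(c(X))\,\rho(w)\rho(X\cdot w)v.
\]
In particular $G_{x,t^+}$ acts on $S_w$ by $\psi_{M(w)}$.
\end{lemma}

\begin{proof}
Let $g=c(X)$ and $\delta=g\cdot w-w\in X\cdot w+\sB_{0^+}$. By (W2), the left side is $\rho(g\cdot w)v=\psi(\frac12\inn{g\cdot w}w)\rho(w)\rho(\delta)v$. Expand $\inn{g\cdot w}w$ in powers of $X$. The linear term is $\tr(M(w)X)$, the quadratic term vanishes, and the rest lies in $\fp$.
\end{proof}

\section{Preliminary: Coefficient systems}\label{sec:coef}

The results of this section are variants of theorems of Schneider--Stuhler, Meyer--Solleveld and Lanard \cite{SS,MS,La}. We need them for lattices in the Heisenberg group as well as for congruence subgroups, so we give proofs.

\subsection{Cells}
Fix $r\ge0$. Let $\Gamma$ be a product of classical groups and let $Z$ be the product of their buildings. We cut the apartments by finitely many periodic families of hyperplanes. This gives a $\Gamma$-invariant, locally finite decomposition of $Z$ into relatively open convex polytopes, called cells. We do this so that the lattices $\fa_{z,t}$ and $\fa_{z,t^+}$ with $t\in\{0,\pm s,\pm r\}$ depend only on the cell of $z$. If $\Gamma$ contains a dual pair, we require the same of $\sB_z$. Then $\Gamma_z$ depends only on the cell of $z$, and it is the stabilizer of that cell.

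We write $z\le z_1$ if $z$ lies in the closure of the cell of $z_1$. In this case, for the above values of $t$,
\begin{equation}\label{eq:nest}
\fa_{z,t^+}\subseteq\fa_{z_1,t^+}\subseteq\fa_{z_1,t}\subseteq\fa_{z,t},
\end{equation}
and likewise for $\sB$ and for the filtration of $\Gamma$.

\begin{lemma}\label{lem:convex}
Let $A_z$ denote either $\Gamma_{z,r^+}$ or $\sB_{z,s^+}$. Let $z\ne z_2$, and let $z_1$ be a point of the open segment $(z,z_2)$ close to $z$. Then $A_z$ is normal in $A_{z_1}$ and
\[
A_{z_1}=A_z\,(A_{z_1}\cap A_{z_2}).
\]
Hence averaging over $A_z$ sends $A_{z_2}$-fixed vectors to $A_{z_1}$-fixed vectors.
\end{lemma}

\begin{proof}
We have $z\le z_1$. In bases splitting $z$ and $z_2$, the lattices consist of matrices with entries in ideals $D_{f^+}$, where each $f$ is an affine function on the segment. The ideal at $z_1$ is contained in the ideal at one of the end points. This proves the identity for $\sB_{z,s^+}$ and $\fa_{z,r^+}$, and hence for $\fg_{z,r^+}$. Finally, if two elements of $\fg_{z_1,r^+}$ are congruent modulo the ideal $\fa_{z,r^+}$ of $\fa_{z,0}$, then so are their Cayley transforms.
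\end{proof}

\subsection{An acyclicity lemma}
A \emph{system} $\cC$ on $Z$ consists of $R$-modules $\cC_z$, depending only on the cell of $z$, and transitive maps $\cC_{z_1}\to\cC_z$ for $z\le z_1$. For a set $\Sigma$ of cells, let $H_\bullet(\Sigma)$ be the homology of the complex $\bigoplus_{\sigma_0<\dots<\sigma_i}\cC_{\sigma_i}$ of chains in $\Sigma$. If $\Sigma$ has a least element $\sigma$, this is $\cC_\sigma$ in degree zero. For the set of all cells, it is the cellular homology $H_\bullet(\cC)$. Let $\Sigma(K)$ be the set of cells which meet a subset $K$.

\begin{lemma}\label{lem:acyclic}
Let $K$ be $Z$ or a finite intersection of closed balls. Let $\cC_z$, for $z\in K$, be a system of submodules of a module $\cV$ whose transition maps are inclusions. Suppose there are projections $\pr_z$ of $\cV$ onto $\cC_z$ such that $\pr_z(\cC_{z_2})\subseteq\cC_{z_1}$ whenever $z_1\in(z,z_2)$ is close to $z$. Then $H_0(\Sigma(K))=\sum_{z\in K}\cC_z$ and the higher homology vanishes.
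\end{lemma}

\begin{proof}
The case $K=Z$ follows by a limit over balls. So let $\Sigma=\Sigma(K)$ be finite and non-empty. We use induction on its size. Fix $o\in K$, let $d(\sigma)$ be the distance from $o$ to $\sigma\cap K$, and let $t=\max_{\Sigma}d(\sigma)$. For $\sigma\in\Sigma$, convexity shows that $\bar\sigma\cap K$ is the closure of $\sigma\cap K$. So $d(\tau)\le d(\sigma)$ if $\sigma\le\tau$. If $t=0$, the cell of $o$ is the least element of $\Sigma$, and we are done.

Suppose $t>0$ and put $\Sigma^-=\{\sigma\mid d(\sigma)<t\}$. Balls are strictly convex. So for $\sigma\in\Sigma\setminus\Sigma^-$, the set $\bar\sigma\cap K$ has exactly one point at distance $t$ from $o$. Let $Y$ be the set of these points. For $z\in Y$ put
\[
\Sigma_z=\{\sigma\in\Sigma\mid z\in\bar\sigma\},\qquad\Sigma_z^-=\Sigma_z\cap\Sigma^-,\qquad\cC_z^-=\sum_{\sigma\in\Sigma^-_z}\cC_\sigma .
\]
Let $0<\varepsilon\ll\delta\ll1$. Then $\Sigma^-=\Sigma(K^-)$, where $K^-$ is the intersection of $K$ with the ball of radius $t-\varepsilon$ about $o$. Intersecting further with the ball of radius $\delta$ about $z$ gives $\Sigma_z^-$. The induction hypothesis therefore applies to these sets. A chain in $\Sigma$ which does not lie in $\Sigma^-$ lies in exactly one $\Sigma_z$, and $\Sigma_z$ has a least element. Hence
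\begin{equation}\label{eq:morse}
H_\bullet(\Sigma,\Sigma^-)=\bigoplus_{z\in Y}H_\bullet(\Sigma_z,\Sigma^-_z)=\bigoplus_{z\in Y}\cC_z/\cC^-_z,
\end{equation}
placed in degree zero. This proves the vanishing.

For the injectivity of $H_0(\Sigma)\to\cV$, suppose that $c_z\in\cC_z$ and that $\sum_{z\in Y}c_z$ lies in $\sum_{\sigma\in\Sigma^-}\cC_\sigma$. We must show that each $c_z$ lies in $\cC^-_z$. If $z_2\in K\setminus\{z\}$ has distance at most $t$ from $o$, then all points of $(z,z_2)$ have distance less than $t$. So $\pr_z(\cC_{z_2})\subseteq\cC_z^-$. Applying $\pr_z$ to the given relation finishes the proof.
\end{proof}

\subsection{Localization}
Let $\Sys(\Gamma)$ be the category of $\Gamma$-equivariant systems, genuine on metaplectic factors, in which $\Gamma_{z,r^+}$ acts trivially on $\cC_z$. We call $\cC$ \emph{cartesian} if all the maps $\cC_{z_1}\to\cC_z^{\Gamma_{z_1,r^+}}$ are bijective. A representation $\pi$ gives the cartesian system $\Loc\pi\colon z\mapsto\pi^{\Gamma_{z,r^+}}$. We put $\pi^{\le r}=\sum_z\pi^{\Gamma_{z,r^+}}$, and we let $\Rep^{\le r}(\Gamma)$ be the category of representations with $\pi=\pi^{\le r}$.

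\begin{prop}\label{prop:loc}
The functor $\Loc$ is an equivalence from $\Rep^{\le r}(\Gamma)$ to the category of cartesian systems. As a functor to $\Sys(\Gamma)$, it has the left adjoint $H_0$.
\end{prop}

\begin{proof}
The adjunction is clear, and $H_0(\Loc\pi)=\pi^{\le r}$ by Lemmas~\ref{lem:convex} and~\ref{lem:acyclic}. Let $\cC$ be cartesian, let $o\in Z$ and put $A=\Gamma_{o,r^+}$. It remains to show that $\cC_o\to H_0(\cC)^A$ is bijective.

Filter the set of cells by their distance from $o$. The first step has homology $\cC_o$. Every later step has relative homology \eqref{eq:morse}. Indeed, near $z$ the system is $z_1\mapsto\cC_z^{\Gamma_{z_1,r^+}}$, so Lemma~\ref{lem:acyclic} applies to $\Sigma_z^-$ with $\cV=\cC_z$. Take $z_1\in(z,o)$ close to $z$. By Lemma~\ref{lem:convex},
\[
\cC_z^{A\cap\Gamma_z}\subseteq\cC_z^{\Gamma_{z_1,r^+}}=\cC_{z_1}\subseteq\cC_z^-.
\]
Taking invariants under a pro-$p$ group is exact. Hence \eqref{eq:morse} has no non-zero $A$-invariants, and the claim follows.
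\end{proof}

\section{A resolution of the Weil representation}\label{sec:res}

Let $\Gamma=G\times G'$ and $r\ge0$. We define the \emph{Weil system} by
\[
\cS_{x,y}:=S^{\sB_{x,y,s^+}}.
\]
It belongs to $\Sys(\Gamma)$, by (W2) if $r=0$ and by Lemma~\ref{lem:action} if $r>0$. It is not cartesian in general. The next statement is due to Pan and Loke--Ma (cf. \cite[Theorem~B.1]{LM}). We include a short proof in our generality.

\begin{prop}\label{prop:pan}
For every $x\in\cB(G)$, we have $S^{G_{x,r^+}}=\sum_{y}\cS_{x,y}$.
\end{prop}

\begin{proof}
We may assume $W\ne0$. Put $S(t)=\sum_yS^{\sB_{x,y,t^+}}$ and let $v$ be fixed by $G_{x,r^+}$. Then $v\in S(t)$ for some $t$. Suppose $t>s$. Let $-2t_1$ be the first jump of $\fa_x$ after $-2t$, so that $0\le t_1<t$. Since the jumps are discrete, it suffices to show that $v\in S(t_1)$.

Average over $G_{x,2t}$. By \eqref{eq:support} and Lemma~\ref{lem:action}, $v$ is a sum of vectors in spaces $S_w$ with $w\in\sB_{x,y,-t}$ and $M(w)\in\fa_{x,-2t_1}$. For such $y$ and $w$ put $\Omega=w+\sB_{x,y,0}$. Then $w_1^\star w_2\in\fa_{x,-2t_1}$ for all $w_1,w_2\in\Omega$. Hence the lattice function
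\[
\cN_u=\sum_{w_1\in\Omega}w_1\Lambda_{x,u+t_1}
\]
satisfies $\cN\subseteq\cN^\sharp$. The midpoint $y_1$ of $\cN$ and $\cN^\sharp$ is self-dual and contains $\cN$. Thus $\Omega\subseteq\sB_{x,y_1,-t_1}$. By duality, $\sB_{x,y_1,t_1^+}$ lies in $\sB_{x,y,0^+}$ and pairs trivially with $w$. So it fixes $S_w$.
\end{proof}

\begin{thm}\label{thm:res}
The cellular chain complex of $\cS$ is a resolution of $\omega^{\le r}$. For fixed $y$, the chain complex of $x\mapsto\cS_{x,y}$ on $\cB(G)$ is a resolution of $\omega^{G'_{y,r^+}}$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:convex}, the averages of $\rho$ over the lattices $\sB_{z,s^+}$ satisfy the hypothesis of Lemma~\ref{lem:acyclic}. Proposition~\ref{prop:pan} identifies the two sums.
\end{proof}

The case $r=0$ is part (iv) of the Main Theorem. Proposition~\ref{prop:pan} also shows that $\omega^{\le r}$ is the same whether it is formed for $G$, for $G'$ or for $G\times G'$.

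\section{Separation of the largest slope}\label{sec:slope}

Fix $n$ at least as large as the $F$-dimensions of $V$ and $V'$, and put $N=2\cdot n!$. Let $r>0$. We call $\beta\in\fg_{x,-r}$ \emph{nilpotent} if $\beta^k\in\fa_{x,-kr^+}$ for some $k$. The first lemma is a form of the Moy--Prasad theory of depth \cite{MP}.

\begin{lemma}\label{lem:depth}
\begin{enumerate}[(i)]
\item If $Nr\notin\bZ$, every $\beta\in\fg_{x,-r}$ is nilpotent.
\item If $\beta$ is nilpotent, there are $x_1$ and $0\le t<r$ such that $G_{x_1,t^+}$ lies in the kernel of $\psi_\beta|_{G_{x,r}}$.
\item For $\pi\in\Rep(G)$, the subrepresentation $\pi^{\le t}$ depends only on $\lfloor Nt\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\Lambda_x$ has at most $n$ jumps modulo $\bZ$. If $\beta^n\notin\fa_{x,-nr^+}$, there are jumps $t,t-r,\dots,t-nr$, and two of them are congruent.

(ii) Put $\Omega=\beta+\fa_{x,-r^+}$. Then $\Omega^k\subseteq\fa_{x,-kr+\delta}$ for some $k$ and $\delta>0$. So $\cN_u=\sum_{i\ge0}\Omega^i\Lambda_{x,u+it}$ is a lattice function when $t$ is slightly less than $r$, and $\Omega\cN_u\subseteq\cN_{u-t}$. Since $\Omega^*=-\Omega$, the same holds for $\cN^\sharp$, and hence for the midpoint $x_1$. Thus $\Omega\subseteq\fa_{x_1,-t}$, and the claim follows by duality.

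(iii) Given $x$ and $t_0\geq 0$, we have $G_{x,t_0^+}\subseteq G_{x_1,t^+}$ for all $(x_1,t)$ near $(x,t_0)$. By compactness of $\Delta$, we get $\pi^{\le t}=\pi^{\le t_0}$ for $t$ slightly larger than $t_0$. So for each vector $v$ there is a least $t\geq 0$ with $v\in\pi^{\le t}$. By (i) and (ii), it lies in $\frac1N\bZ$.
\end{proof}

From now on $Nr\in\bZ$. For $\beta\in\fg_{x,-r}$, the limit
\[
e(\beta):=\lim_{k\to\infty}(\varpi^{Nr}\beta^N)^{k!}
\]
exists in the profinite ring $\fa_{x,0}$. It is a self-adjoint idempotent, namely the projection onto the part of $V$ where the eigenvalues of $\beta$ have valuation exactly $-r$. It does not depend on $x$. The element $\beta$ is nilpotent if and only if $e(\beta)=0$, and pure if and only if $e(\beta)=1$.

\begin{lemma}\label{lem:idem}
Let $t>0$ or $t=0^+$.
\begin{enumerate}[(i)]
\item If $\beta_1\equiv\beta$ modulo $\fg_{x,t-r}$, then $e(\beta_1)\equiv e(\beta)$ modulo $\fa_{x,t}$.
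\item Two self-adjoint idempotents of $\fa_{x,0}$ which are congruent modulo $\fa_{x,t}$ are conjugate under $G_{x,t}$. If they commute, they are equal.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear. In (ii), let $\epsilon_i=2e_i-1$ be the two involutions. Conjugation by $\epsilon_1$ inverts $g=(\epsilon_2\epsilon_1)^{1/2}\in G_{x,t}$, so $g\epsilon_1g^{-1}=g^2\epsilon_1=\epsilon_2$. If they commute, then $\epsilon_2\epsilon_1$ has square $1$ in a pro-$p$ group.
\end{proof}

Let $\cC\in\Sys(G)$. Write $\cC_x^\beta$ for the $\psi_\beta$-eigenspace of $G_{x,s^+}$, where $\beta\in\fg_{x,-r:-s}$. For a self-adjoint idempotent $e\in\fa_{x,0}$, let $\cC_x(e)$ be the sum of those $\cC_x^\beta$ with $e(\beta)\equiv e$ modulo $\fa_{x,s}$. Then
\begin{equation}\label{eq:Ce}
\cC_x=\bigoplus_{e\bmod\fa_{x,s}}\cC_x(e).
\end{equation}
If $x\le x_1$ and $\beta\in\fg_{x_1,-r}$, then \eqref{eq:nest} shows that $\cC^\beta_{x_1}$ maps to $\cC_x^\beta$. So $\cC_{x_1}(e)$ maps to $\cC_x(e)$. Collecting conjugate idempotents, we obtain
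\[
\Sys(G)=\prod_e\Sys(G)_e,
\]
where $e$ runs over the finitely many conjugacy classes of self-adjoint idempotents.

By Proposition~\ref{prop:loc}, $\Rep^{\le r}(G)$ decomposes in the same way. The factor for $e=1$ is $\Rep^r(G)$. By Lemma~\ref{lem:depth}, the factor for $e=0$ is $\Rep^{\le r-1/N}(G)$. Every $\pi$ is the union of its subrepresentations $\pi^{\le r}$, so all these categories are direct factors of $\Rep(G)$.

\section{One positive slope case}\label{sec:pure}

In this section $r>0$ and $\dim V=\dim V'$, so that $G=\rU(V)$ and $G'=\rU(V')$.

\subsection{Structure of orbits}
The following lemma is proved in \cite[\S5.2]{LM} for tame $\beta$.

\begin{lemma}\label{lem:moment}
Let $\beta\in\fg_{x,-r}$ be pure.
\begin{enumerate}[(i)]
\item We have $\beta\in M(W)$ if and only if $V'$ is isometric to $V_\beta$, the space $V$ with the form $\inn{v_1}{\beta v_2}$. In that case $M^{-1}(\beta)$ is one $G'$-orbit of isomorphisms.
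\item Let $M(w)=\beta$. There is exactly one $y\in\cB(G')$ with $w\in\sB_{x,y,-s}$. We denote it by $w[x]$. It satisfies $\Lambda'_{y,t}=w\Lambda_{x,t+s}$ and $\sB_{x,y,t-s}=w\fa_{x,t}=\fa'_{y,t}w$, and $M'(w)$ is pure at $y$.
\item Let $\beta_1\in\beta+\fg_{x,t-r}$ with $t>0$ or $t=0^+$. Then $M(wh)=\beta_1$ for some $h\in1+\fa_{x,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation $M(w)=\beta$ says that $w$ is an isometry $V_\beta\to V'$. This gives (i). Since $\inn{wv}{w\Lambda_{x,u+s}}=\inn v{\Lambda_{x,u-s}}$, the function $t\mapsto w\Lambda_{x,t+s}$ is self-dual. An inclusion between self-dual lattice functions is an equality, and (ii) follows. For (iii), put $m=\beta^{-1}\beta_1\in1+\fa_{x,t}$ and $h=m^{1/2}$. We have $m^*\beta=\beta m$. Hence $h^*\beta=\beta h$ and $h^*\beta h=\beta_1$.
\end{proof}

\begin{prop}\label{prop:eigen}
Let $\beta\in\fg_{x,-r}$ be pure, and let $\omega[\beta]$ be the $\psi_\beta$-eigenspace of $G_{x,s^+}$ in $\omega$. It is zero unless $V'\cong V_\beta$. If $M(w)=\beta$ and $y=w[x]$, then
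\[
\omega[\beta]=\cInd_{G'_{y,s}}^{G'}S_w .
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:pan}, $\omega[\beta]=\sum_y\cS^\beta_{x,y}$. By Lemma~\ref{lem:action}, $\cS_{x,y}^\beta$ is the sum of the $S_w$ with $w\in\sB_{x,y,-s}$ and $M(w)\in\beta+\fg_{x,-s}$.

We claim that the sum over $y$ is direct. The average over $\sB_{x,y,s^+}$ commutes with $G_x$ and is the identity on $\cS^\beta_{x,y}$. For $y_2\ne y$, it maps $\cS^\beta_{x,y_2}$ into $\cS^\beta_{x,y_1}$, where $y_1\in(y,y_2)$ is close to $y$. This last space is zero. Indeed $\sB_{x,y_1,-s}\subseteq\sB_{x,y,-s}$, so any $w$ contributing to it would give $y_1=w[x]=y$. The claim follows.

By Lemma~\ref{lem:moment}, each coset $w+\sB_{x,y,0}$ which occurs contains an element of $M^{-1}(\beta)$. So $G'$ permutes the summands $S_w$ transitively. Since $w+\sB_{x,y,0}=(1+\fa'_{y,s})w$, the stabilizer is $G'_{y,s}$.
\end{proof}

\subsection{Proof of part (iii)}
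The argument follows Howe's treatment of spherical vectors \cite{Ho}: we find vectors which are cyclic for both Hecke algebras.

Let $x,y,w$ be as in Proposition~\ref{prop:eigen}. Let $\cA$ be the quotient of $R[G_{x,s}]$ on which $G_{x,s^+}$ acts by $\psi_{M(w)}$, and define $\cA'$ similarly. By Lemma~\ref{lem:action}, the action on $S_w$ identifies $\cA$ and $\cA'$ with the twisted group algebras of the subspaces
\[
\mathbf u=w\,\fg_{x,s:s^+}\qquad\text{and}\qquad\mathbf u'=\fg'_{y,s:s^+}\,w
\]
of $\sB_{0:0^+}$. We have $\mathbf u'=\mathbf u^\perp$. To see this, write an element of $\sB_0$ as $Y'w$ with $Y'\in\fa'_{y,s}$. It is orthogonal to $\mathbf u$ if and only if $w^\star Y'w$ is self-adjoint modulo $\fa_{x,-s^+}$. This holds if and only if $Y'$ is skew modulo $\fa'_{y,s^+}$.

Thus $\mathbf u_0=\mathbf u\cap\mathbf u'$ is the radical of both subspaces, and $\mathbf u_0^\perp/\mathbf u_0=\mathbf u/\mathbf u_0\oplus\mathbf u'/\mathbf u_0$. Decomposing under the characters $\chi$ of $\mathbf u_0$ gives
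\[
S_w=\bigoplus_\chi\eta_\chi\boxtimes\eta'_\chi,\qquad\cA=\prod_\chi\End(\eta_\chi),\qquad\cA'=\prod_\chi\End(\eta'_\chi),
\]
where $\eta_\chi$ and $\eta'_\chi$ are Heisenberg modules. Choose $\chi$, idempotents $f\in\End(\eta_\chi)$ and $f'\in\End(\eta_\chi')$ with free images of rank one, and a generator $v$ of $ff'S_w$. We call $(f,f',v)$ a \emph{triple}.

Let $\cH$ be the direct sum of the Hecke algebras of the groups $\rU(V)$, for $V$ of the given dimension. Define $\cH'$ similarly and put $\Omega=\bigoplus_{V,V'}\omega^r_{V,V'}$. We view $f$ and $f'$ as idempotents in $\cH$ and $\cH'$. Proposition~\ref{prop:eigen}, applied on both sides, shows that $h\mapsto hv$ gives isomorphisms
\begin{equation}\label{eq:cyclic}
\cH'f'\xrightarrow{\ \sim\ }f\Omega,\qquad\cH f\xrightarrow{\ \sim\ }f'\Omega .
\end{equation}

Let $h\mapsto\check h$ be the anti-involution induced by $g\mapsto g^{-1}$. As the triple varies, the modules $\cH\check f$ form a family of finitely generated projective generators of the source category in (iii). The modules $\cH'f'$ form such a family for the target. Our functor preserves colimits and sends $\cH\check f$ to $f\Omega\cong\cH'f'$. For two triples, it induces the map
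\[
f_2\cH f_1=\Hom(\cH\check f_1,\cH\check f_2)\longrightarrow\Hom(f_1\Omega,f_2\Omega)=f_1'f_2\Omega,
\]
where the last identification is evaluation at $v_1$. This map is $h\mapsto hv_1$, which is bijective by \eqref{eq:cyclic}. Hence the functor is an equivalence. \qed

\subsection{Lifts of types}
Keep $x,y,w$ and $\beta=M(w)$. Let $K\subseteq G_x$ be a subgroup which contains $G_{x,s}$ and preserves $\beta+\fg_{x,-s}$. By Lemma~\ref{lem:moment}, for each $k\in K$ there is $k'\in G'_y$, unique modulo $G'_{y,s}$, such that $(k,k')$ preserves $w+\sB_0$. The elements $k'$ form a group $K'$ with $K/G_{x,s}\cong K'/G'_{y,s}$. The group $K\times_wK'$ of all such pairs acts on $S_w$.

\begin{cor}\label{cor:types}
Let $\lambda$ be a representation of $K$ on which $G_{x,s^+}$ acts by $\psi_{-\beta}$. Put $\lambda'=(S_w\otimes\lambda)_{G_{x,s}}$, a representation of $K'$. The equivalence of part (iii) sends $\cInd_K^G\lambda$ to $\cInd_{K'}^{G'}\lambda'$. In particular, the Hecke algebras of $(K,\lambda)$ and $(K',\lambda')$ are isomorphic.
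\end{cor}

\begin{proof}
The image is $(\omega[\beta]\otimes\lambda)_K$. By Proposition~\ref{prop:eigen}, $\omega[\beta]=\cInd_{K\times_wK'}^{K\times G'}S_w$.
\end{proof}

\section{Proof of the main theorem I: Construction of the equivalences}\label{sec:I}

Fix $r>0$ and a self-adjoint idempotent $e$. Put
\[
V_a=(1-e)V,\quad V_b=eV,\quad L=G(V_a)\times G(V_b),\quad L^\flat=G(V_a)\times\rU(V_b).
\]
The group $L$ maps onto the centralizer of $e$ in $G$. If $G$ is metaplectic, we regard genuine representations of this centralizer as representations of $L$ which are genuine on both factors. The building $\cB(L)=\{x\mid e\in\fa_{x,0}\}$ is a subcomplex of $\cB(G)$, and we write its points as $x=(x_a,x_b)$.

Write $\fg=\fl\oplus\fn$, where $\fl$ is block diagonal and $\fn$ is block off-diagonal. An element $X\in\fn$ is determined by its block $A\in\Hom_D(V_a,V_b)$. Let $\fl_x^\natural$ be the set of $\beta=(\beta_a,\beta_b)\in\fl_{x,-r}$ with $e(\beta)=e$. This means that $\beta_a$ is nilpotent and $\beta_b$ is pure. The symbol $\bb$ will denote a coset of $\fl_{x,-r^+}$ in $\fl_x^\natural$. Let $\Sys^\natural(L^\flat)$ be the direct factor of $\Sys(L^\flat)$ in which each $L_{x,r}$ acts through the characters $\psi_\bb$. We will show that it is equivalent to $\Sys(G)_e$.

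\subsection{Restriction to the smaller building}\label{sec:restrict}
For $x\in\cB(L)$ put $J_x=c(\fl_{x,r}\oplus\fn_{x,s})$. By \eqref{eq:cayley}, this is a group, and $G_{x,s}=L_{x,s}J_x$. Let $\cC\in\Sys(G)_e$ and put $\cE_x=\cC_x(e)$.

Conjugation by $G_{x,s}$ preserves each coset $\beta+\fg_{x,-s}$. So by Lemma~\ref{lem:idem}, the cosets which contribute to $\cE_x$ are exactly those which meet $\fl_x^\natural$. In other words, $\cE_x$ is the largest submodule of $\cC_x$ such that
\begin{equation}\label{eq:E}
G_{x,r^+}\text{ and }c(\fn_{x,s^+})\text{ act trivially, and }L_{x,r}\text{ acts through the }\psi_\bb.
\end{equation}
Thus $\cE$ is an $L$-equivariant system on $\cB(L)$ with an action of $J_x$ on $\cE_x$ satisfying \eqref{eq:E}. The two actions agree on $L_{x,r}=L\cap J_x$. They are compatible with conjugation by $L$, and the maps $\cE_{x_1}\to\cE_x$ are $J_{x_1}$-linear.

The functor $\cC\mapsto\cE$ is an equivalence onto the category of all such objects. Its inverse is
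\[
\cC_z=\Big(\bigoplus_{g\in G,\ g^{-1}z\in\cB(L)}g\otimes\cE_{g^{-1}z}\Big)\Big/\big(gl\otimes v=g\otimes lv,\ \ gj\otimes v=g\otimes jv\big),
\]
where $l\in L$ and $j\in J_{g^{-1}z}$, with transition maps induced by those of $\cE$. Indeed, by Lemma~\ref{lem:idem}, $g_1eg_1^{-1}\equiv geg^{-1}$ modulo $\fa_{z,s}$ if and only if $g_1\in gJ_{g^{-1}z}L$. So this module has one summand $g\otimes\cE_{g^{-1}z}$ for each term of \eqref{eq:Ce}. By \eqref{eq:E}, that summand is $\cC_z(geg^{-1})$.

\subsection{A system of Heisenberg modules}\label{sec:kappa}
Let $V'_b$ run over the isometry classes of $(-\epsilon)$-Hermitian spaces with $\dim V_b'=\dim V_b$. For each one, fix a Weil representation $\omega_{ab}$ of the dual pair $(V_a,V'_b)$. It acts on the model $S_{ab}$ attached to $W_{ab}=\Hom_D(V_a,V'_b)$.

In the metaplectic case, that is when $G$ is odd orthogonal or metaplectic, let $\cL_w$ be the family of lines in Lemma~\ref{lem:cover}, indexed by the isomorphisms $w\colon V_b\to V'_b$. In all other cases put $\cL_w=R$. These choices are made once for each pair of spaces.

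Let $x\in\cB(L)$ and let $\bb$ be given. By Lemma~\ref{lem:moment}, there is exactly one $V'_b$ for which the set
\[
I_{x,\bb}=\{w\colon V_b\to V'_b\mid M(w)\in\bb_b\}
\]
is non-empty. The group $\rU(V'_b)\times P_x$ acts transitively on it, where $P_x=1+\End_D(V_b)_{x_b,0^+}$.

\begin{definition}
Let $\kappa_{x,\bb}$ be the module of functions $f$ on $I_{x,\bb}$ such that
\[
f(w)\in\cL_w\otimes S_{ab}^{\sB_{x_a,w[x_b],0^+}},\qquad f(g'wh)=g'f(w)\quad\text{for }g'\in\rU(V'_b),\ h\in P_x.
\]
\end{definition}

If $G$ is odd orthogonal, then $\cL$ and $\omega_{ab}$ are both genuine for $\Mp(V'_b)$, so $\rU(V'_b)$ does act on their product. If $g'wh=w$, then $g'\in\rU(V'_b)_{w[x_b],0^+}$. By (W2), \emph{evaluation at any $w$ is therefore an isomorphism onto $\cL_w\otimes S_{ab}^{\sB_{0^+}}$.} We give these modules three structures.

\subsubsection{Heisenberg action}
Let $w\in I_{x,\bb}$ and choose $\beta\in\bb$ with $\beta_b=M(w)$. Put $T(A)=\beta_b^{-1}A\beta_a$. This operator preserves each $\fn_{x,t}$ and is topologically nilpotent. Block multiplication gives
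\[
\inn{X_1}{X_2}_\beta=\tr\big(A_1^*(\beta_bA_2-A_2\beta_a)\big)=\inn{wA_1}{w(1-T)A_2}.
\]
Moreover $T$ is self-adjoint for the form $\inn{wA_1}{wA_2}=\tr(A_1^*\beta_bA_2)$. Hence
\begin{equation}\label{eq:j}
j_w\colon(\fn,\inn{\ }{\ }_\beta)\to W_{ab},\qquad X\mapsto-w\,(1-T)^{1/2}A
\end{equation}
is a symplectic isomorphism. It maps $\fn_{x,s+t}$ onto $\sB_{x_a,w[x_b],t}$. The induced map on $\fn_{x,s:s^+}$ depends only on $\bb$ and $wP_x$. So the formula $(Xf)(w)=\rho(j_wX)f(w)$ makes $\kappa_{x,\bb}$ the Heisenberg module of $(\fn_{x,s:s^+},\inn{\ }{\ }_\beta)$.

By \eqref{eq:cayley}, $J_x$ acts on $\kappa_{x,\bb}$, with $c(X)$ acting as $X$ and with $L_{x,r}$ acting by $\psi_\bb$. Conversely, a $J_x$-module satisfying \eqref{eq:E} with the single character $\psi_\bb$ is a module over the twisted group algebra of $\fn_{x,s:s^+}$. By (W1), it is the tensor product of $\kappa_{x,\bb}$ with a multiplicity module.

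\subsubsection{Equivariance}
An element $l=(l_a,l_b)\in L$ defines a map $\kappa_{x,\bb}\to\kappa_{lx,l\bb l^{-1}}$ by $(lf)(w)=(l_b\otimes\omega_{ab}(l_a))f(wl_b)$, where $l_b$ acts on $\cL$. It intertwines $X$ with $lXl^{-1}$. Under this action, as opposed to that of $J_x$, the group $L_{x,r}$ acts trivially. If $G$ is metaplectic, the action is genuine on $\Mp(V_b)$ and factors through $\Sp(V_a)$.

\subsubsection{Transition maps}
Let $x\le x_1$, and let $\bb\subseteq\bb_1$ be cosets at $x$ and $x_1$. Then $I_{x,\bb}\subseteq I_{x_1,\bb_1}$, $P_x\subseteq P_{x_1}$ and $\fn_{x,s^+}\subseteq\fn_{x_1,s^+}$. Restriction of functions gives a $J_{x_1}$-linear isomorphism
\begin{equation}\label{eq:trans}
\kappa_{x_1,\bb_1}\xrightarrow{\ \sim\ }\kappa_{x,\bb}^{\,\fn_{x_1,s^+}},
\end{equation}
as one sees by evaluating at a point of $I_{x,\bb}$. Being restriction maps, these are transitive and $L$-equivariant.

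\subsection{The equivalence}
For $\cC\in\Sys(G)_e$ we define
\begin{equation}\label{eq:D}
\cD_x=\bigoplus_\bb\cD_{x,\bb},\qquad\cD_{x,\bb}=\Hom_{J_x}(\kappa_{x,\bb},\cE_x).
\end{equation}

\begin{prop}\label{prop:equiv}
The assignment $\cC\mapsto\cD$ is an equivalence $\Sys(G)_e\to\Sys^\natural(L^\flat)$. The system $\cC$ is cartesian if and only if $\cD$ is.
\end{prop}

\begin{proof}
We have $\cE_x=\bigoplus_\bb\kappa_{x,\bb}\otimes\cD_{x,\bb}$. An action of $L$ on $\cE$ as in Section~\ref{sec:restrict} is the same as an action of $L^\flat$ on $\cD$ in which $L_{x,r}$ acts on $\cD_{x,\bb}$ by $\psi_\bb$.

Let $x\le x_1$. A $J_{x_1}$-linear map $\cE_{x_1}\to\cE_x$ sends the $\bb_1$-component into the $\fn_{x_1,s^+}$-invariants of the components with $\bb\subseteq\bb_1$. By \eqref{eq:trans} and (W1), it is the same as a family of maps $\cD_{x_1,\bb_1}\to\cD_{x,\bb}$ for $\bb\subseteq\bb_1$. Such a family is an $L_{x_1,r}$-linear map $\cD_{x_1}\to\cD_x$. Transitivity and equivariance correspond, because they hold for $\kappa$. This proves the first assertion.

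By equivariance, $\cC$ is cartesian if and only if $\cC_{x_1}\to\cC_x^{G_{x_1,r^+}}$ is bijective on $e$-components for all $x\le x_1$ in $\cB(L)$. Here the components are taken at $x_1$. By \eqref{eq:E}, the component of the target is
\[
\bigoplus_{\bb\subseteq\fl_{x_1,-r}}\kappa_{x,\bb}^{\,\fn_{x_1,s^+}}\otimes\cD_{x,\bb}.
\]
On the other hand, $\cD_x^{L_{x_1,r^+}}=\bigoplus_{\bb\subseteq\fl_{x_1,-r}}\cD_{x,\bb}$. The second assertion now follows from \eqref{eq:trans}.
\end{proof}

Under Proposition~\ref{prop:loc}, the cartesian objects of $\Sys^\natural(L^\flat)$ correspond to the representations which lie in $\Rep^{\le r-1/N}$ for $G(V_a)$ and in $\Rep^r$ for $\rU(V_b)$. Call this category $\Rep^\natural(L^\flat)$. We obtain an equivalence
\[
\Phi_r\colon\Rep^{\le r}(G)\xrightarrow{\ \sim\ }\prod_e\Rep^\natural(L^\flat).
\]
The equivalence of Proposition~\ref{prop:equiv} commutes with the left adjoints of the inclusions of cartesian systems. Hence
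\begin{equation}\label{eq:H0}
\Phi_r(H_0(\cC))\cong H_0(\cD)\qquad\text{for every }\cC\in\Sys(G)_e,\text{ cartesian or not.}
\end{equation}

\subsection{Proof of part (i)}
For $e=0$ we take $\omega_{ab}$ to be trivial, so that $\Phi_r$ is the identity on $\Rep^{\le r-1/N}(G)$. Apply $\Phi_r$, then apply $\Phi_{r-1/N}$ to the factor $G(V_a)$, and continue down to depth zero. This defines $\Phi_G$ on $\Rep^{\le r}(G)$, compatibly as $r$ increases. By the end of Section~\ref{sec:slope}, these equivalences assemble to the required one. \qed

\begin{remark}
The functor $\Phi_r$ is explicit on types. Let $\lambda=\bigoplus_\bb\lambda_\bb$ be a representation of $L^\flat_x$, where $L_{x,r}$ acts on $\lambda_\bb$ by $\psi_\bb$. By \eqref{eq:D} and Frobenius reciprocity, $\Phi_r^{-1}$ sends $\cInd_{L^\flat_x}^{L^\flat}\lambda$ to $\cInd_{L_xJ_x}^G\big(\bigoplus_\bb\kappa_{x,\bb}\otimes\lambda_\bb\big)$.
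\end{remark}

\section{Proof of the main theorem II: Decomposition of the Weil representation}\label{sec:II}

Section~\ref{sec:I} applies without change to $G\times G'$, with a pair of idempotents $(e,e')$ and the modules $\kappa\otimes\kappa'$. By \eqref{eq:D}, the resulting functor is $\Phi_r\boxtimes\Phi'_r$, the composite of the functors for the two groups. In view of \eqref{eq:H0} and Theorem~\ref{thm:res}, we have to compute the system $\cD$ attached to the Weil system $\cS$.

\subsection{Block decomposition}
Put $W_{ij}=\Hom_D(V_i,V'_j)$ for $i,j\in\{a,b\}$, and $W_{\mathrm{off}}=W_{ab}\oplus W_{ba}$. Let $(x,y)\in\cB(L)\times\cB(L')$.

\begin{lemma}\label{lem:blocks}
The module $\cS_{x,y}(e,e')$ is the sum of the spaces $S_w$ with $w=w_a+w_b\in\sB_{-s}\cap(W_{aa}\oplus W_{bb})$, where $M(w_a)$ and $M'(w_a)$ are nilpotent and $M(w_b)$ and $M'(w_b)$ are pure. It is zero unless $\dim V_b=\dim V'_b$.
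\end{lemma}

\begin{proof}
By Lemma~\ref{lem:action}, $S_w$ contributes if and only if $e(M(w))\equiv e$ modulo $\fa_{x,s}$ and $e(M'(w))\equiv e'$ modulo $\fa'_{y,s}$. From $wM(w)=-M'(w)w$ we get $w\,e(M(w))=e(M'(w))\,w$. So the two congruences imply $we-e'w\in\sB_0$, and we may take $w$ block diagonal. By Lemma~\ref{lem:idem}, the congruences are then equalities. Finally, $w_b$ is bijective since $w_b^\star w_b$ and $w_bw_b^\star$ are invertible.
\end{proof}

Assume $\dim V_b=\dim V'_b$. Let $\omega_{ab}$ and $\omega_{ba}$ be the Weil representations fixed in the definitions of $\kappa$ and $\kappa'$. There are Weil representations $\omega_{aa}$ and $\omega_{bb}$ of the pairs $(V_a,V'_a)$ and $(V_b,V'_b)$ such that
\begin{equation}\label{eq:four}
\omega|_{L\times L'}=\omega_{aa}\otimes\omega_{bb}\otimes\omega_{ab}\otimes\omega_{ba}.
\end{equation}
Indeed, for any initial choice the two sides differ by a character of the four isometry groups which is trivial on pro-$p$ subgroups. We absorb it into the first two factors.

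Let $\cS^\natural$ be the system on $\cB(L)\times\cB(L')$ whose value at $(x,y)$ is $\bigoplus S_{w_a}\otimes S_{w_b}\subseteq\omega_{aa}\otimes\omega_{bb}$, with $w$ as in Lemma~\ref{lem:blocks}. The lemma says that
\[
\cS_{x,y}(e,e')=\cS^\natural_{x,y}\otimes S_{\mathrm{off}}^{\sB_{0^+}}.
\]
By Lemma~\ref{lem:action}, $(X,X')\in\fn_{x,s}\oplus\fn'_{y,s}$ acts on the summand indexed by $w$ through the operator $\rho(\iota_w(X,X'))$ on the last factor. So that factor is a Heisenberg module, as in \cite[\S8]{LM}. We must identify it with $\kappa\otimes\kappa'$ in a way which is coherent in $x$, $y$ and $w$.

\subsection{A key lemma}
Equip $\fn\oplus\fn'$ with the forms attached to $\beta=M(w)$ and $\beta'=M'(w)$. We have two isometries from this space to $W_{\mathrm{off}}$. One is $\iota_w$, by \eqref{eq:iota}. The other is the sum $j$ of the maps \eqref{eq:j} for $G$ and for $G'$, formed with $w_b$, $\beta_a$ and $\beta'_a$.

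\begin{lemma}\label{lem:key}
The element $u_w=\iota_wj^{-1}$ of $\Sp(W_{\mathrm{off}})$ preserves the lattice function $\sB$ and lies in a pro-$p$ subgroup. Let $\tilde u_w\in\Mp(W_{\mathrm{off}})$ be its canonical lift. The action of $\tilde u_w$ on $S_{\mathrm{off}}^{\sB_{0^+}}$ depends only on $w$ modulo $\sB_{-s^+}$.
\end{lemma}

\begin{proof}
Let $A\in\Hom_D(V_a,V_b)$ and $A'\in\Hom_D(V'_a,V'_b)$ be the blocks of $X$ and $X'$. The $W_{ab}$-component of $\iota_w(X,X')$ is $A'w_a-w_bA$. The other component is given by the same formula with the roles of $V$ and $V'$ exchanged. Hence $\iota_w=\iota_{w_b}(1-Q)$, where
\[
Q(A,A')=\big(w_b^{-1}A'w_a,\ (w_b^\star)^{-1}Aw_a^\star\big).
\]
The map $\iota_{w_b}$ carries $\fn_{x,s+t}\oplus\fn'_{y,s+t}$ onto $\sB_t\cap W_{\mathrm{off}}$, and $Q$ preserves this filtration. We have
\[
Q^2(A,A')=(\beta_b^{-1}A\beta_a,\ \beta_b'^{-1}A'\beta'_a).
\]
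So $Q$ is topologically nilpotent and $j=\iota_{w_b}(1-Q^2)^{1/2}$. Therefore
\[
u_w=\iota_{w_b}(1-Q)(1-Q^2)^{-1/2}\iota_{w_b}^{-1}.
\]
This preserves $\sB$, and $u_w-1$ is topologically nilpotent. The first assertion follows.

Let $P$ be the pro-$p$ group of elements of $\Sp(W_{\mathrm{off}})$ which preserve $\sB$ and act trivially on its graded pieces. By the last formula, changing $w$ by an element of $\sB_{-s^+}$ multiplies $u_w$ by an element of $P$. The closed group generated by $u_w$ and $P$ is pro-$p$, so the canonical lift is a homomorphism on it. By (W2), $P$ acts trivially on $S_{\mathrm{off}}^{\sB_{0^+}}$.
\end{proof}

\begin{prop}\label{prop:weil}
The $(e,e')$-component $\cD$ of the image of $\cS$ is isomorphic to $\cS^\natural$ as an $L^\flat\times L'^\flat$-equivariant system.
\end{prop}

\begin{proof}
Let $v\in S_{w_a}\otimes S_{w_b}$, and let $\bb$ and $\bb'$ be the cosets of $M(w)$ and $M'(w)$. Define
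\begin{equation}\label{eq:Psi}
\Psi(v)\colon\kappa_{x,\bb}\otimes\kappa'_{y,\bb'}\to S_w,\qquad f\otimes f'\mapsto v\otimes\tilde u_w\big(f(w_b)\otimes f'(w_b^\star)\big).
\end{equation}
Here we use $\cL_{w_b}\otimes\cL_{w_b^\star}=R$. By Lemma~\ref{lem:key}, this does not depend on the block diagonal representative $w$ of its coset. Since $\tilde u_w$ intertwines $\rho\circ j$ with $\rho\circ\iota_w$, the map $\Psi(v)$ is $J_x\times J'_y$-linear. Evaluation at $w_b$ and $w_b^\star$ is bijective, so (W1) shows that $\Psi\colon\cS^\natural_{x,y}\to\cD_{x,y}$ is an isomorphism.

Let $\gamma\in L\times L'$. It sends $v$ to the summand indexed by $\gamma\cdot w$. By the definitions in Section~\ref{sec:kappa}, the value of $\gamma(f\otimes f')$ at $\gamma\cdot w_b$ is $(\omega_{ab}\otimes\omega_{ba})(\gamma)$ applied to the value of $f\otimes f'$ at $w_b$. By uniqueness of lifts, $(\omega_{ab}\otimes\omega_{ba})(\gamma)$ conjugates $\tilde u_w$ to $\tilde u_{\gamma\cdot w}$. Together with \eqref{eq:four}, this shows that $\Psi$ is equivariant.

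Finally let $z\le z_1$, and let $w$ index a summand at $z_1$. The transition map of $\cS$ includes the space $S_w$ formed at $z_1$ into the space $S_w$ formed at $z$, with the same $w$. The operator $\tilde u_w$ depends only on $w$, and the transition maps of $\kappa$ and $\kappa'$ are restrictions of functions. So \eqref{eq:Psi} is the same formula at $z_1$ and at $z$, and $\Psi$ commutes with the transition maps.
\end{proof}

\subsection{Proof of part (ii)}
Consider the tensor product of the Weil systems of $(V_a,V'_a)$ and $(V_b,V'_b)$. By Lemmas~\ref{lem:convex} and~\ref{lem:acyclic} and Proposition~\ref{prop:pan}, its $H_0$ is $\omega_{aa}^{\le r}\boxtimes\omega_{bb}^{\le r}$. The system $\cS^\natural$ is its component in $\Sys^\natural$. So Theorem~\ref{thm:res}, \eqref{eq:H0} and Proposition~\ref{prop:weil} show that the $(e,e')$-component of $(\Phi_r\boxtimes\Phi'_r)(\omega^{\le r})$ is
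\[
H_0(\cS^\natural)=\omega_{aa}^{\le r-1/N}\boxtimes\omega^r_{bb}
\]
when $\dim V_b=\dim V'_b$. Otherwise it is zero by Lemma~\ref{lem:blocks}. Induction on $Nr$ proves (ii) for $\omega^{\le r}$, and $\omega$ is the union of these summands. The proof of the Main Theorem is complete. \qed

\section{Applications}\label{sec:app}

\subsection{Lifts of irreducible representations}
Let $R$ be an algebraically closed field of characteristic different from $p$. Irreducible representations are then admissible \cite{Vi}, and those of a product are tensor products. For $\pi$ irreducible, put
\[
\Theta_i(\pi)=H_i(\rU(V),\omega\otimes\pi^\vee).
\]
Thus $\Theta=\Theta_0$ is the big theta lift. Write $\Phi_G(\pi)=\pi_0\boxtimes(\boxtimes_{r>0}\pi_r)$. By part (iii), for each $r>0$ there is exactly one $V'_r$ with $\dim V'_r=\dim V_r$ to which $\pi_r$ lifts, and its big theta lift $\theta(\pi_r)$ is irreducible.

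\begin{cor}\label{cor:irr}
All $\Theta_i(\pi)$ vanish unless $V'\cong V'_0\oplus\bigoplus_{r>0}V'_r$ for some $V'_0$. In that case, for all $i$,
\[
\Phi_{G'}(\Theta_i(\pi))\cong\Theta_i(\pi_0)\boxtimes\Big(\mathop{\boxtimes}_{r>0}\theta(\pi_r)\Big),
\]
where $\Theta_i(\pi_0)$ is formed for $(V_0,V'_0)$. In particular, $\Theta(\pi)$ and $\Theta(\pi_0)$ have isomorphic lattices of subrepresentations. If $V_0=0$, then $\Theta(\pi)$ is irreducible or zero, and the higher lifts vanish.
\end{cor}

\begin{proof}
The functor $\Pi\mapsto(\Pi\otimes\pi^\vee)_{\rU(V)}$ from $\Rep(G\times G')$ to $\Rep(G')$ is left adjoint to $\pi'\mapsto\pi\boxtimes\pi'$. So it and its derived functors are compatible with $\Phi_G$ and $\Phi_{G'}$. Now apply part (ii) and the K\"unneth formula. The factors with $r>0$ have no higher homology, because the functor in part (iii) is exact. If $V_0=0$, then $\omega_{V_0,V'_0}$ is a character.
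\end{proof}

\subsection{Depth zero}
Let $R$ be arbitrary again. Tensoring the second resolution in Theorem~\ref{thm:res} with $\pi$ gives the following formula.

\begin{cor}\label{cor:zero}
Let $\pi\in\Rep^0(G)$ and $y\in\cB(G')$. Consider the finite complex of $G'_y/G'_{y,0^+}$-modules with terms
\[
\bigoplus_{\dim\sigma=i}\big(\overline\omega_{(\sigma,y)}\otimes\pi^{G_{\sigma,0^+}}\big)_{G_\sigma},
\]
where $\sigma$ runs over the $G$-orbits of cells in $\cB(G)\times\{y\}$. Its $H_0$ is the module of $G'_{y,0^+}$-invariants in $(\omega\otimes\pi)_G$. If $\mathbb Q\subseteq R$, its $H_i$ is the module of $G'_{y,0^+}$-invariants in $H_i(\rU(V),\omega\otimes\pi)$. \qed
\end{cor}

Each term of this complex is a theta lift over the residue field.

\subsection{Close local fields}
Let $r\ge0$. We say that $(F,D,\psi,V,V')$ and a second such tuple, denoted by dots, are \emph{$r$-close} if the following data are given.
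\begin{enumerate}[(a)]
\item Additive isomorphisms $D_t/D_{(t+r)^+}\cong\dot D_t/\dot D_{(t+r)^+}$ for all real $t$. They must respect products, involutions, the natural maps between these quotients, and the characters $\psi\circ\tr$ for $t=-r$.
\item Witt bases of $V$ and $\dot V$, and of $V'$ and $\dot V'$, whose Gram matrices correspond. Here an entry of valuation $t$ is read in $D_t/D_{(t+r)^+}$.
\end{enumerate}
A tuple in characteristic $p$ is $r$-close to a tuple over any $p$-adic field with the same residue field and with absolute ramification index greater than $r$. The next result extends Kazhdan's comparison \cite{Ka} to the Weil representation.

\begin{cor}
For $r$-close tuples, there are equivalences $\Rep^{\le r}(G)\simeq\Rep^{\le r}(\dot G)$ and $\Rep^{\le r}(G')\simeq\Rep^{\le r}(\dot G')$ which carry $\omega^{\le r}$ to a twist of $\dot\omega^{\le r}$ by a character.
\end{cor}

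\begin{proof}
An equivariant system is the same as its restriction to $\Delta$, with the actions of the stabilizers. The Witt bases identify $\Delta$ with $\dot\Delta$. Entry by entry, they also identify the rings with involution $\fa_{x,0:r^+}$ and $\dot\fa_{x,0:r^+}$, compatibly with \eqref{eq:nest}. The unitary group of $\fa_{x,0:r^+}$ is $\rU(V)_x/G_{x,r^+}$, because a representative $g$ can be corrected to $g(g^*g)^{-1/2}$. The metaplectic covers of the stabilizers are identified compatibly by the splittings $\mathsf s_x$ of Appendix~\ref{sec:cover}, whose ratios are the same for both fields. Hence $\Sys(G)\simeq\Sys(\dot G)$, and cartesian systems correspond. The same holds for $G'$ and for $G\times G'$. Proposition~\ref{prop:loc} gives the equivalences, and they commute with $H_0$.

In the same way, the groups $\sB_{z,-s:s^+}$ are identified, with their pairings and group actions. So $\cS$ and $\dot\cS$ become two equivariant systems of Heisenberg modules for the same groups. By (W1), they differ by an equivariant system of rank one with bijective transition maps. The product of the buildings is simply connected, so such a system is given by a character. Now apply Theorem~\ref{thm:res}.
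\end{proof}

\appendix
\section{A double cover of the general linear group}\label{sec:cover}

Let $V$ be a quadratic space and $V'$ a symplectic space of the same dimension over $F$. Let $I\subseteq\Hom(V,V')$ be the set of isomorphisms.

\begin{lemma}\label{lem:cover}
There is an $\rO(V)\times\Mp(V')$-equivariant family $(\cL_w)_{w\in I}$ of free $R$-modules of rank one, genuine for $\Mp(V')$, with the following properties.
\begin{enumerate}[(i)]
\item For each pro-$p$ subgroup $P\subseteq\GL(V)$, the lines over a coset $wP$ are identified with one another. These identifications are equivariant and compatible with inclusions of cosets. Pro-$p$ subgroups of $\rO(V)$ and of $\Mp(V')$ act through them.
\item The family $\cL\otimes\cL$ is trivial, with all these structures.
\end{enumerate}
\end{lemma}

When the roles of $V$ and $V'$ are exchanged, we put $\cL_{w^\star}=\cL_w$.

\begin{proof}
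We first recall the standard double cover of $\GL(E)$, for an $F$-space $E$, in an elementary form. For a finite abelian group $A$ of odd order, let $o(A)$ be the $\{\pm1\}$-torsor of orientations of the finite set $A$. Translations are even permutations. So lexicographic ordering gives associative isomorphisms $o(A)\cong o(A_1)\otimes o(A/A_1)$ for subgroups $A_1$. If $A$ is an $\ff$-space, then by Zolotarev's lemma $\GL(A)$ acts on $o(A)$ by the quadratic character $\chi^A$ of the determinant.

For lattices $\Lambda,\Lambda'$ in $E$, let $[\Lambda:\Lambda']$ be the torsor of isomorphisms $o(\Lambda/\Lambda'')\to o(\Lambda'/\Lambda'')$. It does not depend on the common sublattice $\Lambda''$. The pairs $(g,\xi)$ with $\xi\in[g\Lambda:\Lambda]$ form a double cover $\widetilde\GL(E)$, which is canonically independent of $\Lambda$. Each lattice gives a splitting over its stabilizer. If $\fp\Lambda\subseteq\Lambda'\subseteq\Lambda$, the two splittings differ by $\chi^{\Lambda/\Lambda'}$.

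Now let $E$ be quadratic or symplectic, with isometry group $H$, and let $\widetilde H$ be the preimage of $H$. Both groups act on the simply connected building with strict fundamental domain $\Delta$. So each is the direct limit of the stabilizers of the faces of $\Delta$ \cite[II.12.21]{BH}. Let $\mathsf s_x$ be the splitting over $H_x$ given by $\Lambda_{x,0^+}$. For $x\le x_1$, the splittings $\mathsf s_x$ and $\mathsf s_{x_1}$ differ by $\chi^A$, where $A=\Lambda_{x_1,0^+}/\Lambda_{x,0^+}$. This is an isotropic subspace of $\Lambda_{x,0:0^+}$, and $A^\perp/A=\Lambda_{x_1,0:0^+}$.

Suppose $E$ is quadratic. Let $\nu_x$ be the quadratic character of the spinor norm on $\rO(\Lambda_{x,0:0^+})$. Then $\nu_x=\chi^A\nu_{x_1}$ on $H_{x_1}$. Hence the maps $\nu_x\mathsf s_x$ glue to a splitting over $\rO(E)$.

Suppose $E$ is symplectic. Let $\xi_x$ be the action of $H_x$ on the complex Schr\"odinger model of $E$ which lifts the projective Weil action and which is the finite Weil representation on the $\Lambda_{x,0^+}$-invariants. In a finite Weil representation, the stabilizer of $A$ acts on the $A$-invariants by $\chi^A$ times the Weil representation of $A^\perp/A$ (cf. \cite{Ge} and \cite[\S A.1]{LM}). So $\xi_x=\chi^A\xi_{x_1}$. Hence the maps $\pm\mathsf s_x(g)\mapsto\pm\xi_x(g)$ glue to a homomorphism $\widetilde H\to\mathbb C^\times\cdot\Mp(E)$. Since $\Sp(E)$ is perfect, it is an isomorphism onto $\Mp(E)$.

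Finally, identify $V$ and $V'$ with one vector space $E$, so that $I=\GL(E)$. Let $\cL$ be the sign line bundle of $\widetilde\GL(E)\to I$. By the above, $\Mp(V')$ acts on the left and $\rO(V)$ acts on the right. The unique lifts of pro-$p$ subgroups give (i), and (ii) is clear.
\end{proof}

\end{document}
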